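\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Mean curvature flow from collapsing Ricci flows]{Ricci flows with collapsing time-slices:\\ Mean curvature flow in the limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that mean curvature flow is a limit of collapsing Ricci flows with uniformly bounded scalar curvature. Given a smooth null-homologous mean curvature flow of codimension three inside a closed Ricci flow, we construct closed Ricci flows of one dimension higher which collapse onto the given one, and whose curvature concentrates along the moving submanifold. There the scalar curvature exceeds the ambient one by $|H|^2$ in the limit. The result covers every smooth flow of closed embedded hypersurfaces in Euclidean space. It also shows that, under a scalar curvature bound, points whose initial distance tends to zero may separate at a definite speed, even when the limit is a static flat torus.
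\end{abstract}

\maketitle

\section{Introduction}
Hamilton \cite[Section 17]{Ham} raised the problem of controlling distances along a Ricci flow from little information on the curvature. Under a scalar curvature bound and a lower bound for the entropy, such control was obtained by Chen--Wang \cite{CW} and Bamler--Zhang \cite{BZ}. Huang \cite{Huang} allowed the initial data to collapse, assuming bounds on the diameter and on the doubling and Poincar\'e constants. Recently Li--Qu--Song--Wu \cite{LQSW} removed these assumptions, and proved that distances are $1/2$-H\"older in time and that the time-slices subconverge.

This brings forward the other question in \cite{Huang}: what evolves in the limit, and by what law? When the full curvature is bounded, the metrics at different times are uniformly equivalent. The \emph{worldlines} $t\mapsto(p,t)$ then identify the limits of different time-slices, and one gets a single space with an evolving metric. One might hope for the same picture under a scalar curvature bound, at least if the limit is smooth.

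We show that a second geometric flow appears. The curvature may concentrate on a submanifold which travels through the limit space, carrying worldlines with it, and the law of motion is mean curvature flow. We write $H$ for the mean curvature vector and $R$ for the scalar curvature.

\begin{theorem}\label{thm:main}
Let $n\ge5$, and let $(B^{n-1},b(t))$, $t\in[0,T]$, be a Ricci flow on a closed, connected, oriented manifold. Let $F_t:N^{n-4}\to B$, $t\in[0,T]$, be a smooth family of embeddings of a closed oriented manifold, such that $\partial_tF=H$ with respect to $b(t)$ and $[F_0(N)]=0$ in $H_{n-4}(B;\mathbb Z)$.

Then there is a closed manifold $M^n$ with a circle action that fixes a copy of $N$ and is free elsewhere. For all small $\eps>0$, there are invariant Ricci flows $(M,g_\eps(t))$, $t\in[0,T]$, and smooth surjections $\Pi_{\eps,t}:M\to B$ whose fibers are the orbits, with the following properties. Here $r(p)$ is the $b(t)$-distance from $\Pi_{\eps,t}(p)$ to $\Pi_{\eps,t}(N)$, the constant $C$ is independent of $\eps$, and limits as $\eps\to0$ are uniform in $t$.
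\begin{enumerate}
\item \emph{(Collapse)} $\Pi_{\eps,t}$ changes distances by $o(1)$, and $(\Pi_{\eps,t})_*dV_{g_\eps(t)}/(2\pi\eps)\to dV_{b(t)}$. The diameter, doubling constant and $L^2$-Poincar\'e constant of $g_\eps(t)$ are at most $C$.
\item \emph{(Motion)} $\Pi_{\eps,t}|_N\to F_t$ uniformly, and $\Pi_{\eps,t}(N)\to F_t(N)$ smoothly. On all of $M$ we have $|\partial_t\Pi_{\eps,t}|\le C\eps/(r+\eps)$.
\item \emph{(Concentration)} $|\Rm|\le C+C\eps(r+\eps)^{-3}$. The measures $(\Pi_{\eps,t})_*(|\Rm|^2dV_{g_\eps(t)})$ converge to a universal positive multiple of the volume measure of $F_t(N)$. On $N$ we have $\eps|\Rc|\to2|H|$.
\item \emph{(Scalar curvature)} Uniformly on $M$,
\begin{equation}\label{eq:main}
R_{g_\eps(t)}=R_{b(t)}\circ\Pi_{\eps,t}+\frac{\eps}{2r+\eps}\,|H|^2+o(1),
\end{equation}
where $H$ is evaluated at a nearest point of $F_t(N)$. In particular $|R_{g_\eps(t)}|\le C$.
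\end{enumerate}
\end{theorem}

\begin{remark}
No smallness is required of $T$. The behavior is also stable: it persists under perturbations of $g_\eps(0)$ of size $\eps^{n+4}$, which need not respect the circle action. See Proposition \ref{prop:exact}.
\end{remark}

Taking a large flat torus for $B$, we recover the classical flow.

\begin{corollary}\label{cor:euclid}
Let $F_t:N^m\to\RR^{m+k}$, $t\in[0,T]$, be a smooth embedded mean curvature flow of a closed orientable manifold, with $m\ge1$ and $k\le3$. There are closed Ricci flows $(M^{m+4},g_\eps(t))$, $t\in[0,T]$, with uniformly bounded scalar curvature, which collapse to a static flat torus and contain $N$ as a totally geodesic submanifold, such that
\[
d_{g_\eps(t)}(p,q)\to|F_t(p)-F_t(q)|\quad\text{and}\quad R_{g_\eps(t)}(p)\to|H|^2(p,t)
\]
uniformly for $p,q\in N$ and $t\in[0,T]$.
\end{corollary}

So curve shortening is a limit of five-dimensional Ricci flows, and the flow of surfaces in $\RR^3$ is a limit of six-dimensional ones. The familiar analogy between bounded $R$ and bounded $H$ becomes an identity in this limit. For the distance distortion problem we obtain the following.

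\begin{corollary}\label{cor:worldlines}
In Theorem \ref{thm:main}, for each $p\in N$ there are points $q_\eps\in M$ such that
\[
d_{g_\eps(t)}(p,q_\eps)\to d_{b(t)}\bigl(F_t(p),F_0(p)\bigr)\quad\text{uniformly in }t\in[0,T].
\]
In particular $d_{g_\eps(0)}(p,q_\eps)\to0$, while $d_{g_\eps(t)}(p,q_\eps)$ has a positive limit whenever $F_t(p)\neq F_0(p)$.
\end{corollary}

Thus, under the hypotheses of \cite{Huang}, the worldlines need not induce a map between the limits of two time-slices. Moreover, the bound for $|\Rc|$ by the inverse of the curvature scale (see \cite{Wang,LQSW}) is attained up to a constant at every time, wherever $H\ne0$. A closed Ricci flow of high dimension can become singular with bounded scalar curvature \cite{OpenAI}. In our examples, by contrast, neither the flows nor their limit have a singularity.

Mean curvature flow in a Ricci flow background was studied by Lott \cite{Lott} and by Magni--Mantegazza--Tsatis \cite{MMT}, with the coupled system as the starting point. Theorem \ref{thm:main} derives that system from the Ricci flow alone. Mean curvature flow is also known as the singular limit of the Allen--Cahn, Ginzburg--Landau and abelian Higgs equations \cite{dMS,Ilm,BOS,PPS}. In those equations a small parameter fixes the width of the defect. The Ricci flow has no parameter, and $\eps$ enters only through the initial metric.

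Our defect is the Taub--NUT metric, the Kaluza--Klein monopole of \cite{GP,Sor}. In physics a family of such monopoles represents a brane, and branes are expected to renormalize by mean curvature \cite{BS}. Taub--NUT bubbles are familiar in the collapse of metrics with special holonomy, see \cite{Fos,Li}. For the Ricci flow, Brendle--Kapouleas \cite{BK} and Deruelle--Ozuch \cite{DO} glued Eguchi--Hanson bubbles at isolated orbifold points, where the bubble parameters obey ordinary differential equations. The closest analogue of our theorem is perhaps Hintz's gluing of small black holes along timelike geodesics \cite{Hintz}.

We now explain why mean curvature appears. The Taub--NUT space fibers over $\RR^3$ by three harmonic functions $x=(x_1,x_2,x_3)$. Put $o_\xi=\nabla^2\langle\xi,x\rangle$, a tensor of size $|\xi|/\eps$ when the circles have length $2\pi\eps$ at infinity. Place a Taub--NUT space over each normal space of a submanifold moving with normal velocity $v$. To leading order,
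\[
\Rc\approx o_H\qquad\text{and}\qquad\partial_tg\approx-2o_v .
\]
The Ricci flow equation therefore reads $v=H$.

To turn this into a proof we follow the scheme of de Mottoni--Schatzman \cite{dMS} and X.~Chen \cite{Chen} for the Allen--Cahn equation. We solve the equation up to a high power of $\eps$, and then close the argument with a lower bound for the spectrum of the linearization. That bound is the delicate point. The curvature has size $\eps^{-2}$, and the stability of Taub--NUT only gives the lower bound $-C/\eps$, which would allow errors to grow like $e^{Ct/\eps}$. We improve it to $-C$. The reason is that the zero modes $o_\xi$ are Hessians, and along a Ricci flow the Hessian intertwines the heat operator with the linearized flow.

Section 2 collects the background. Section 3 constructs a first approximation, which is corrected to any order in Section 4. The scalar curvature is estimated in Section 5, and the spectrum in Section 6. Section 7 proves the results above, and Section 8 discusses what remains open.

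\section{Background}
Throughout, $m=n-4$. On symmetric two-tensors, $\Delta_Lh=\Delta h+2\Rm(h)-\Rc\circ h-h\circ\Rc$, with the convention $\Rm(g)=\Rc$. ``Invariant'' always refers to the circle action.

\subsection{Evolution equations}
For a vector field $\bS=\partial_t+Y$ on space-time and a time-dependent tensor $A$, put $\Lie_{\bS}A=\partial_tA+\Lie_YA$. If $\Lie_\bS g+2\Rc_g=0$, then the pull-back of $g$ by the flow of $Y$ is a Ricci flow. If instead $\Lie_\bS g+2\Rc_g=e$, the usual computations \cite[Chapter 2]{CLN} give, for any function $u$,
\begin{align}
(\bS-\Delta)R&=2|\Rc|^2+\nabla^2e+\Rc*e,\label{eq:evolR}\\
(\Lie_\bS-\Delta_L)\nabla^2u&=\nabla^2(\bS u-\Delta u)+\nabla e*\nabla u,\label{eq:commute}
\end{align}
where the terms containing $e$ stand for universal contractions.

For a background metric $g$ and a small $h$, let $W(h)^k=(g+h)^{ij}(\Gamma(g+h)-\Gamma(g))_{ij}^k$ be DeTurck's vector field. Then
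\begin{equation}\label{eq:deturck}
2\Rc_{g+h}-\Lie_{W(h)}(g+h)=2\Rc_g-\Delta_Lh+Q(h).
\end{equation}
Here $Q(h)$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$, with coefficients that are smooth functions of $h$.

\subsection{The Taub--NUT metric}
Let $X=\mathbb C^2$, and let $x:X\to\RR^3$ be the Hopf map, with $r:=|x|=|z|^2/2$. Let $\vartheta$ be the standard connection form on $X\setminus\{0\}$, of period $2\pi$. The Taub--NUT metric is \cite{GH}
\[
\tau_\eps=V|dx|^2+\eps^2V^{-1}\vartheta^2,\qquad V=1+\frac{\eps}{2r},\qquad \eps\,d\vartheta=\pm *dV .
\]
It extends smoothly to the origin, where it equals $\eps|dz|^2$. It is complete, hyperk\"ahler and $U(2)$-invariant, and a dilation identifies it with $\eps^2\tau_1$. We set
\[
\rho=r+\eps,\qquad d\mu=(2\pi\eps)^{-1}dV_{\tau_\eps}.
\]
The push-forward of $d\mu$ to $\RR^3$ is $V\,dx$. So on a fixed set $\{r\le\text{const}\}$,
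\begin{equation}\label{eq:integrals}
\int\rho^{-2}d\mu\le C,\qquad\int\rho^{-3}d\mu\le C|\log\eps|,\qquad\int\rho^{-4}d\mu\le C\eps^{-1}.
\end{equation}
On functions of $x$ the Laplacian is $V^{-1}\Delta_{\RR^3}$. In particular,
\begin{equation}\label{eq:barrier}
-\Delta\rho^{-\kappa}\ge\kappa(1-\kappa)\rho^{-\kappa-2}\qquad\text{for }0<\kappa<1 .
\end{equation}

For $\xi\in\RR^3$ the function $\langle\xi,x\rangle$ is harmonic, and its gradient has squared norm $|\xi|^2/V$. Since $\tau_\eps$ is Ricci-flat, the Hessian $o_\xi:=\nabla^2\langle\xi,x\rangle$ satisfies
\begin{equation}\label{eq:o}
\tr o_\xi=0,\qquad\dv o_\xi=0,\qquad\Delta_Lo_\xi=0,\qquad2|o_\xi|^2=|\xi|^2\Delta V^{-1}.
\end{equation}
The last identity gives $|o_\xi|=2|\xi|/\eps$ at the origin and $\int_X\langle o_\xi,o_\eta\rangle d\mu=\pi\eps\langle\xi,\eta\rangle$. We also have $|\nabla^jo_\xi|\le C_j|\xi|\eps\rho^{-2-j}$ and $|\nabla^j\Rm|\le C_j\eps\rho^{-3-j}$. Finally, let $\zeta_\xi=c(\eps/\rho)^2o_\xi$, with the numerical constant $c>0$ chosen so that
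\[
\int_X\langle\zeta_\xi,o_\eta\rangle\,d\mu=2\pi\eps\langle\xi,\eta\rangle .
\]

\subsection{The model operator}
Let $L_0=\nabla^*\nabla-2\Rm$ act on sections of $\mathrm{Sym}^2(\RR^m\oplus T^*X)$ over $X$. This is $-\Delta_L$ of $\RR^m\times X$, acting on tensors that are constant along $\RR^m$. Let $q_0(h)=\int(|\nabla h|^2-2\langle\Rm(h),h\rangle)\,d\mu$.

\begin{lemma}\label{lem:inner}
\emph{(a)} There is $c>0$, independent of $\eps$, such that
\[
q_0(h)\ge c\int(|\nabla h|^2+\rho^{-2}|h|^2)\,d\mu
\]
for every compactly supported $h$ that is $L^2$-orthogonal to all $\zeta_\xi$.

\emph{(b)} Let $0<\kappa<1$, and let $f$ be invariant with $|\nabla^jf|\le A_j\rho^{-2-\kappa-j}$ for all $j$. There is a unique pair $(h,\eta)$, with $\eta\in\RR^3$ and with $h$ invariant, tending to zero at infinity and orthogonal to all $\zeta_\xi$, such that
\[
L_0h=f-\zeta_\eta .
\]
Moreover $|\nabla^jh|\le C_j\rho^{-\kappa-j}$ and $|\eta|\le C_0\eps^{-1-\kappa}$, where $C_j$ depends only on $j$, $m$, $\kappa$ and finitely many $A_i$.
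\end{lemma}

\begin{proof}
By scaling we take $\eps=1$. For large $r$, the components of an invariant tensor in the coframe $(dx,\vartheta)$ are functions on $\RR^3$. So invariant solutions obey scale-invariant interior estimates on Euclidean balls of radius $r/2$.

(a) Kato's inequality and \eqref{eq:barrier} with $\kappa=1/2$ give the Hardy inequality $\int\rho^{-2}|h|^2\le4\int|\nabla h|^2$. Let $\dot H^1$ be the completion of $C_c^\infty$ in the norm $\|\nabla h\|_{L^2}$. As $|\Rm|\le C\rho^{-3}$, the curvature term of $q_0$ is compact on $\dot H^1$. It therefore suffices to show that $q_0\ge0$, with null space $\{o_\xi\}$.

The curvature term only involves the traceless symmetric tensors of $X$. These form the bundle $\Lambda^+\otimes\Lambda^-$, and the parallel K\"ahler forms trivialize $\Lambda^+$. On this bundle $L_0$ is three copies of the Hodge Laplacian of $\Lambda^-$. Hence $q_0\ge0$, and its null space is three copies of the space of closed anti-self-dual forms $\omega\in\dot H^1$. The $o_\xi$ span a three-dimensional subspace, so we must show that there is at most one such $\omega$ up to scale.

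First, $\omega$ is invariant, by an argument of Hitchin \cite{Hit}. The generator $K$ of the action satisfies $|K|+\rho|\nabla K|\le C$. So the closed anti-self-dual form $\omega'=\Lie_K\omega=d\,i_K\omega$ lies in $L^2$, and so does $\rho^{-1}i_K\omega$. Integrating $\omega'\wedge\omega'$ by parts against cut-off functions gives $\omega'=0$.

Thus $i_K\omega=d\psi$ for a smooth invariant function $\psi$, and $\omega=\vartheta\wedge d\psi\pm V*d\psi$. For one choice of sign this expression is closed when $\Delta_{\RR^3}\psi=0$, and it gives the K\"ahler forms for linear $\psi$. The other sign is the anti-self-dual one, and then closedness reads $\Delta_{\RR^3}(V\psi)=0$. Interior estimates give $|\omega|\le C\rho^{-1/2}$, so $\psi$ grows sublinearly. As $\psi$ is bounded near the origin, $V\psi$ is a combination of $1$ and $1/r$. So $d\psi$ is a multiple of $dV^{-1}$, as required.

(b) Exhaust $X$ by compact domains and use Kato's inequality with the barrier \eqref{eq:barrier}. This shows that if $|f'|\le\rho^{-2-\kappa}$, then $\nabla^*\nabla h'=f'$ has a unique solution tending to zero, and $|h'|\le C\rho^{-\kappa}$.

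Choose $\eta$ so that $f-\zeta_\eta$ is orthogonal to all $o_\xi$, and solve $\nabla^*\nabla h'=f-\zeta_\eta$. Integration by parts shows that $L_0h'$ is orthogonal to the $o_\xi$. The same is then true of $2\Rm(h')=f-\zeta_\eta-L_0h'$. This tensor is bounded by $C\rho^{-3}$, so it lies in the dual of $\dot H^1$. By the proof of (a), there is an invariant $h''\in\dot H^1$ of controlled norm with $L_0h''=2\Rm(h')$. Interior estimates give $|h''|\le C\rho^{-1/2}$. Then $|\nabla^*\nabla h''|\le C\rho^{-3}$, and so $|h''|\le C\rho^{-\kappa}$. We take $h=h'+h''-o_\xi$ for a suitable $\xi$. The bounds on derivatives follow from interior estimates.

For uniqueness, suppose $f=0$. The barrier gives $|h|\le C\rho^{-3/4}$, so $h\in\dot H^1$. Pairing with the $o_\xi$ gives $\eta=0$, and then $h=0$ by the proof of (a).
\end{proof}

By uniqueness, the solution operator in (b) is linear, independent of $\kappa$, and equivariant under $U(2)\times GL(m)$.

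\section{A first approximation along a moving submanifold}

\subsection{The manifold}
Identify $N$ with $F_0(N)$, and a tubular neighborhood of it with $\{r<4r_0\}$ in its $b(0)$-normal bundle $\nu$. We write points of $\nu$ as $(y,x)$, with $r=|x|$. Extend $r$ smoothly to the rest of $B$ with values at least $4r_0$, and put $\rho=r+\eps$. The next lemma is classical; compare \cite{Lev}.

\begin{lemma}
There is a closed manifold $M$ with a circle action whose quotient map is a smooth map $\pi:M\to B$, as follows. Over $B\setminus N$ it is a principal circle bundle. Over the tubular neighborhood, it is the fiberwise Hopf map $E\to\nu$ of a Hermitian bundle $E\to N$ of rank two.
\end{lemma}

\begin{proof}
The Thom class in $H^3(B,B\setminus N;\mathbb Z)$ maps to the Poincar\'e dual of $[N]$, which is zero. So it comes from a class in $H^2(B\setminus N;\mathbb Z)$ of degree one on each normal sphere. Take the circle bundle with this Chern class. Over the unit sphere bundle of $\nu$, fiberwise Hodge theory provides a connection whose curvature is rotationally symmetric on each sphere. Over each sphere we then see the Hopf bundle with its standard connection. The automorphisms of that bundle which preserve the connection and cover rotations form the group $U(2)$. This defines $E$, and we glue in its zero section.
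\end{proof}

We often omit $\pi^*$ when pulling back covariant tensors.

\subsection{Charts and the approximate metric}
Choose isometries $\iota_t$ from $\nu$ to the normal bundles of $F_t$, smooth in $t$, with $\iota_0=\mathrm{id}$. If $r_0$ is small, isotopy extension gives diffeomorphisms $\Psi_t$ of $B$ with
\begin{equation}\label{eq:chart}
\Psi_t(y,x)=\exp^{b(t)}_{F_t(y)}(\iota_tx)\qquad\text{for }r<4r_0 .
\end{equation}

We will need to displace $F$ slightly. For a small time-dependent section $\phi$ of $\nu$, let $F^\phi_t=\exp^{b(t)}_{F_t}(\iota_t\phi)$. Transfer $\iota$ to $F^\phi$ by parallel transport, orthogonal projection and polar decomposition. Use \eqref{eq:chart} with these data on $\{r<3r_0\}$, and interpolate with $\Psi$ on $\{3r_0<r<4r_0\}$ by a fixed cut-off. This gives diffeomorphisms $\Psi^\phi_t$, depending smoothly on the $1$-jet of $\phi$. We call $\Psi^\phi$ a \emph{chart}.

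The section $\phi$ may depend on $\eps$ and on an auxiliary parameter $s\in[0,1]$. A family of smooth objects on $B$ or $N$ is called \emph{bounded} if all its derivatives, including those in $t$ and $s$, are bounded independently of $\eps$. All charts below are bounded.

Fix a chart. Until Section 7 we write $b$ for the pull-back of $b(t)$ by the chart, and $\bT_B=\partial_t+Y$ for the pull-back of $\partial_t$. Then $\Lie_{\bT_B}b+2\Rc_b=0$. Let $\gamma$, $I\!I$, $H$, $v$ and $D$ be the induced metric, second fundamental form, mean curvature, normal velocity and normal connection of $F^\phi$, transferred to $\nu$. Near $N$, split $Y=Y^{\rm hor}+Y^{\rm ver}$ using $D$. Then
\begin{equation}\label{eq:fermi}
b=\gamma-2\langle x,I\!I\rangle+|Dx|^2+b_2,\qquad Y^{\rm ver}|_N=-v,
\end{equation}
where $b_2$ is bounded and vanishes to second order along $N$.

Together with a fixed connection on $\det E$, the connection $D$ determines a unitary connection on $E$. This extends $\vartheta$ to a connection form on $\{0<r<3r_0\}$. Interpolating with a fixed connection on $\{2r_0<r<3r_0\}$, we get a connection form $\vartheta$ on $M\setminus N$. Let $\chi(r)$ be a cut-off function equal to $1$ for $r\le r_0$ and supported in $\{r<2r_0\}$. On $M$ we put $V=1+\eps\chi/(2r)$ and
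\[
\hat g=b+(V-1)|Dx|^2+\eps^2V^{-1}\vartheta^2,\qquad
\bT=\partial_t+Y-(1-V^{-1})Y^{\rm ver},
\]
where vector fields are lifted to $\ker\vartheta$. Near $N$, the tensor $V|Dx|^2+\eps^2V^{-1}\vartheta^2$ is $\tau_\eps$ on the fibers of $E$, and the lift of $V^{-1}\partial_{x_j}$ is the fiberwise gradient of $x_j$. So $\hat g$ and $\bT$ are smooth on all of $M$.

The connection on $E$ splits $TM$ into $TN$ and the tangent spaces of the fibers. Through this splitting, $L_0$ acts fiberwise on $\{r<2r_0\}$, and $o_\xi$ and $\zeta_\xi$ are defined there for sections $\xi$ of $\nu$.

\subsection{Weighted estimates}
Coordinates on $N$ and a unitary trivialization of $E$ identify $\{r<2r_0\}$ locally with a subset of $\RR^m\times X$. Away from $N$ we use \emph{outer coframes}, consisting of a smooth local coframe of $B$ and the form $\theta=\eps\vartheta$.

Let $w$ be a finite sum of monomials $\eps^a\rho^c$. For an invariant tensor $A$, we write $A=O(w)$ if both of the following hold, with constants independent of $\eps$.
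\begin{itemize}
\item On $\{r<2r_0\}$, we have $|\partial_y^\alpha\partial_t^i\partial_s^j\nabla^lA|\le C_{\alpha,i,j,l}\,w\rho^{-l}$ for all orders. Here $\nabla$ is the connection of $(X,\tau_\eps)$, and the norm is that of $dy^2+\tau_\eps$.
\item On $\{r>r_0\}$, each derivative of the components of $A$ in outer coframes is at most $Cw$.
\end{itemize}
So derivatives in $y$, $t$ and $s$ are free, while a fiber derivative costs $\rho^{-1}$. On $\{r\ge\eps\}$ the outer coframes and their duals are $O(1)$. There it is equivalent to ask that the components of $A$ remain bounded by $Cw$ under all products of $\partial_t$, $\partial_s$ and smooth vector fields of $B$ tangent to $N$. We use this last condition to define $O(r^c)$ for tensors on $B\setminus N$. For sections over $N$, $O(\eps^a)$ means $\eps^a$ times a bounded family.

For example, bounded covariant tensors on $B$ pull back to $O(1)$. The Killing fields of $U(2)$ are $O(\rho)$, and $o_\xi=O(\eps\rho^{-2})$ if $\xi$ is bounded.

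In a trivialization let $\bar g=\gamma+\tau_\eps$. By \eqref{eq:fermi}, on $\{r<r_0\}$,
\begin{equation}\label{eq:expand}
\hat g-\bar g=-2\langle x,I\!I_{ab}\rangle dy^ady^b+2\,dy^aK_a^\flat+O(\rho^2),
\end{equation}
where the $K_a(y,t)$ are the Killing fields given by the connection on $E$. In particular $\hat g-\bar g=O(\rho)$. So the two Levi-Civita connections differ by $O(1)$, and the two curvature tensors differ by $O(\rho^{-1})$. Also, the splitting of $TM$ given by the connection differs from the product splitting by $O(\rho)$.

Let $P=\Lie_\bT-\Delta_{L,\hat g}$. Let $P_B=\Lie_{\bT_B}-\Delta_L$ be the corresponding operator of the product $(B,b)\times\RR$, acting on $\RR$-invariant symmetric two-tensors. Away from $N$ we identify these with invariant tensors on $M$, matching $\theta$ with the unit one-form of $\RR$.

\begin{lemma}\label{lem:first}
If $h=O(w)$, then
\begin{equation}\label{eq:models}
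(P-L_0)h=O(w\rho^{-1})\ \text{ on }\{r<2r_0\},\qquad(P-P_B)h=O(\eps w\rho^{-3})\ \text{ on }\{r\ge\eps\}.
\end{equation}
Moreover $\Rm_{\hat g}=O(1+\eps\rho^{-3})$, and
\begin{equation}\label{eq:first}
\Rc_{\hat g}=\Rc_b+\chi o_H+O(\eps/\rho),\qquad\Lie_\bT\hat g=-2\Rc_b-2\chi o_v+O(\eps/\rho).
\end{equation}
If $u$ is a bounded function on $B$ with normal gradient $\xi$ along $N$, then
\begin{equation}\label{eq:hess}
\nabla^2_{\hat g}u=\nabla_b^2u+\chi o_\xi+O(\eps/\rho),\qquad\bT u=\bT_Bu+O(\eps/\rho).
\end{equation}
\end{lemma}

\begin{proof}
The first estimate in \eqref{eq:models} follows from $\hat g-\bar g=O(\rho)$ and $\bT-\partial_t=O(1)$. The formula for $\bT u$ is immediate from the definition.

On $\{r\ge\eps\}$ put $\sigma=\eps/r\in[0,1]$. Call a function \emph{regular} if it is a smooth function of $(y,t,s,x/r,r,\sigma)$, up to $r=0$ and $\sigma=0$. Away from $N$ this means smooth in the point of $B$ and in $(t,s,\sigma)$. In outer coframes, the components of $\hat g$ and $\bT$ are regular, and at $\sigma=0$ they are those of $b+\theta^2$ and $\bT_B$. The components of $r\,d\theta$, $\partial_t\theta$ and $r\chi o_\xi$ are regular and divisible by $\sigma$. Also, $r$ times a smooth vector field of $B$ preserves regularity and divisibility by $\sigma$. This proves the second estimate in \eqref{eq:models} and the bound for $\Rm_{\hat g}$.

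Now let $A$ be one of the three remaining error terms. The same reasoning shows that $r^2A$ is regular and vanishes at $\sigma=0$. Suppose we know that $A=O(1)$. Fix the chart and regard $\eps$ as a free variable. Then $r^2A$ vanishes to second order at $r=0$. By Taylor's theorem $A/\sigma$ is regular, with bounds depending only on those of the chart and of $u$. Hence $A=O(\eps/\rho)$ on $\{r\ge\eps\}$. On $\{r\le\eps\}$ this is the same as $A=O(1)$.

It remains to prove $A=O(1)$ near $N$. For the Hessian, write $u=u|_N+\langle\xi,x\rangle+O(\rho^2)$ and compare the connections of $\hat g$ and $\bar g$. For the Lie derivative, \eqref{eq:fermi} gives
\[
\bT=\partial_t+Y^a(y,0,t)\partial_{y^a}-\nabla^{\tau_\eps}\langle v,x\rangle+O(\rho),
\]
and so $\Lie_\bT\hat g=-2o_v+O(1)$.

For the Ricci tensor, expand around $\bar g$ with $k=\hat g-\bar g=O(\rho)$. The tensor $\Rc_{\bar g}$, the nonlinear terms, and the linear terms containing a $y$-derivative are all $O(1)$. Hence
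\[
2\Rc_{\hat g}=L_0k+\Lie_{(\dv k)^\sharp}\bar g-\nabla^2\tr k+O(1),
\]
where only fiber derivatives are taken. The functions $x_j$ are harmonic, and Killing fields of a Ricci-flat metric are harmonic and divergence free. So both explicit terms in \eqref{eq:expand} are annihilated by $L_0$ and by $\dv$. Their total trace is $-2\langle x,H\rangle$. Therefore $\Rc_{\hat g}=o_H+O(1)$.
\end{proof}

\section{Correcting the approximation to any order}
For an invariant $h$, let $W(h)$ be DeTurck's vector field with background $\hat g$, and put
\[
\cE(h)=\Lie_{\bT-W(h)}(\hat g+h)+2\Rc_{\hat g+h}.
\]
By \eqref{eq:deturck} and \eqref{eq:first},
\begin{equation}\label{eq:E}
\cE(h)=2\chi o_{H-v}+f_0+Ph+Q(h),\qquad f_0=O(\eps/\rho).
\end{equation}
If $h=O(\eps)$ and $h'=O(w)$ with $w\le C\eps$, then
\begin{equation}\label{eq:Q}
Q(h+h')-Q(h)=O(\eps w\rho^{-2}).
\end{equation}
We first make $\cE(h)$ small modulo the tensors $\zeta_\eta$, and then remove these by moving the submanifold. Each step loses derivatives. This is harmless, because the symbol $O$ controls all derivatives and we take only finitely many steps.

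\subsection{The linear problem on the base}
\begin{lemma}\label{lem:outer}
There is a linear right inverse $f\mapsto h$ of $P_B$ on smooth tensors over $B\times[0,T]$, defined for each $s$ separately, with the following properties. If $f=O(r^{-2-\kappa})$ with $0<\kappa<1$, then $h=O(r^{-\kappa})$. If $f=O(r^{-1})$, then $h=O(1)$.
\end{lemma}

\begin{proof}
Extend $b$, $Y$ and $f$ to a slightly longer interval $[-t_0,T]$ by Seeley's operator in the variable $t$. This operator is linear and bounded on each $C^k$ \cite{See}. Cut off $f$ near $t=-t_0$, and solve $P_Bh=f$ with zero initial data.

Where $h\ne0$, Kato's inequality gives $(\bT_B-\Delta)|h|\le C|h|+|f|$. Near $N$ we have
\[
(\bT_B-\Delta)r^{-\kappa}\ge\kappa(1-\kappa)r^{-2-\kappa}-Cr^{-1-\kappa}.
\]
So a multiple of $e^{C't}(\chi r^{-\kappa}+C')$ is a barrier when $C'$ is large, and $|h|\le Cr^{-\kappa}$. Interior estimates on parabolic cylinders of radius comparable to $r$ give $|\nabla^l\partial_t^ih|\le Cr^{-\kappa-l-2i}$.

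Let $\mathcal X$ be a product of $\partial_t$, $\partial_s$ and derivatives along vector fields tangent to $N$. We claim that $\mathcal Xh$ obeys the same bounds as $h$, and argue by induction on the number of factors. The tensor $P_B\mathcal Xh-\mathcal Xf$ is a sum of spatial operators of order at most two, with bounded coefficients, applied to tensors $\mathcal X'h$ with fewer factors. By induction, $|\nabla^l\partial_t^iP_B\mathcal Xh|\le Cr^{-2-\kappa-l-2i}$. Since $\mathcal Xh$ vanishes near $t=-t_0$, the previous paragraph applies to it. This proves the first property.

If $f=O(r^{-1})$, we now know that $h=O(r^{-1/2})$. In the coordinates $(y,x)$, by \eqref{eq:fermi}, the operator $P_B+\Delta_x$ takes $O(r^c)$ to $O(r^{c-1})$. So $\Delta_xh=O(r^{-3/2})$ componentwise. The Newton potential of $r^{-3/2}$ on a three-dimensional ball is bounded. Hence $h$ and all its derivatives in $(y,t,s)$ are uniformly bounded. Interior estimates in $x$ give $h=O(1)$.
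\end{proof}

\subsection{Solving modulo the zero modes}
\begin{proposition}\label{prop:projected}
Fix $K\ge2$. For every family $\phi=O(\eps^{1/2})$ and all small $\eps$, there are an invariant tensor $h=O(\eps)$ and a section $\eta$ of $\nu$ such that
\[
\cE(h)=\chi\zeta_\eta+O(\eps^K),\qquad\eta=H-v+O(\eps^{3/4}).
\]
For given $\eps$ and $s$, the pair $(h,\eta)$ depends only on the section $\phi$ at that $\eps$ and $s$.
\end{proposition}

\begin{proof}
Let $\beta_\lambda=\beta(r/\lambda)$, where $\beta$ is a fixed cut-off function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.

\emph{The first correction.} Since $F$ is a mean curvature flow, $H-v=O(\eps^{1/2})$. By Lemma \ref{lem:outer} we solve $P_Bh'=-\beta_\eps f_0$ with $h'=O(\eps)$, and put $h=\beta_\eps h'$. By \eqref{eq:models} we have $Ph+f_0=O(\eps^2\rho^{-3})$; this also covers the terms supported in $\{r\le2\eps\}$. So \eqref{eq:E} and \eqref{eq:Q} give $\cE(h)=O(\eps^{3/2}\rho^{-5/2})$.

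\emph{The induction.} Suppose that $h=O(\eps)$, $\eta=O(1)$ and
\begin{equation}\label{eq:induct}
\cE(h)=\chi\zeta_\eta+f,\qquad f=O(\eps^a\rho^{-5/2}),\qquad a\ge\tfrac32 .
\end{equation}
Split $f=f_1+f_2$ with $f_2=\beta_{\sqrt\eps}f$. In addition to the bound for $f$, the supports give
\[
f_1=O(\eps^{a+1/8}\rho^{-11/4}),\qquad f_2=O(\eps^{a-1/8}r^{-9/4}).
\]

Solve $L_0h_1=f_1-\zeta_{\eta_1}$ on each fiber of $E$ by Lemma \ref{lem:inner}(b). The solution operator is equivariant, so $h_1$ is globally defined. In a trivialization it commutes with derivatives in $(y,t,s)$. Using $\kappa=1/2$ and $\kappa=3/4$, we get
\[
h_1=O(\eps^a\rho^{-1/2}),\qquad h_1=O(\eps^{a+1/8}\rho^{-3/4}),\qquad\eta_1=O(\eps^{a-3/2}).
\]
Solve $P_Bh_2=f_2$ by Lemma \ref{lem:outer}. Using $\kappa=1/2$ and $\kappa=1/4$, we get
\[
h_2=O(\eps^ar^{-1/2}),\qquad h_2=O(\eps^{a-1/8}r^{-1/4}).
\]
Apply \eqref{eq:models} with the second bound for each of $h_1$ and $h_2$:
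\begin{align*}
P(\chi h_1)&=f_1-\chi\zeta_{\eta_1}+O(\eps^{a+1/8}\rho^{-7/4}),\\
P(\beta_\eps h_2)&=f_2+O(\eps^{a+7/8}\rho^{-13/4}).
\end{align*}
Since $\eps\le\rho\le C$, both errors are $O(\eps^{a+1/8}\rho^{-5/2})$. The correction $\chi h_1+\beta_\eps h_2$ is $O(\eps^a\rho^{-1/2})$, and hence $O(\eps)$. By \eqref{eq:Q} it changes $Q$ by $O(\eps^{a+1}\rho^{-5/2})$. So $h-\chi h_1-\beta_\eps h_2$ and $\eta+\eta_1$ satisfy \eqref{eq:induct} with $a+1/8$ in place of $a$. We stop when $a\ge K+5/2$. All operations were performed at fixed $s$.

\emph{The coefficient $\eta$.} By \eqref{eq:E}, \eqref{eq:Q} and \eqref{eq:models},
\begin{equation}\label{eq:leading}
\cE(h)=2\chi o_{H-v}+L_0h+O(\eps/\rho)\qquad\text{on }\{r<2r_0\}.
\end{equation}
Pair this with $\chi o_\xi$ on a fiber, where $\xi$ is a constant unit vector in a trivialization. The tensor $L_0(\chi o_\xi)$ is $O(\eps)$ and is supported in $\{r\ge r_0\}$. So $L_0h$ contributes $O(\eps^2)$. By \eqref{eq:integrals}, the last term contributes $O(\eps^2|\log\eps|)$. Removing $\chi$ from the two remaining integrals costs $O(\eps^2)$. Thus
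\[
2\pi\eps\langle\eta,\xi\rangle=2\pi\eps\langle H-v,\xi\rangle+O(\eps^2|\log\eps|),
\]
together with all derivatives in $(y,t,s)$.
\end{proof}

\begin{remark}
The same pairing shows that the law of motion is forced. Build $\hat g$ and $\bT$ from an arbitrary smooth family of embeddings, independent of $\eps$. Suppose that $g=\hat g+h$ solves $\Lie_\bS g+2\Rc_g=0$, with $h=O(\eps)$ and $\bS=\bT+O(\eps/\rho)$. Then $\cE(h)=\Lie_Ug$ with $U=O(\eps/\rho)$. As $\dv o_\xi=0$, this pairs with $\chi o_\xi$ to give $O(\eps^2|\log\eps|)$. Letting $\eps\to0$, we find $v=H$.
\end{remark}

\subsection{Adjusting the submanifold}
\begin{proposition}\label{prop:approx}
For each $K\ge2$ there are $\phi=O(\eps^{3/4})$ and an invariant $h=O(\eps)$ such that $\cE(h)=O(\eps^K)$ in the chart $\Psi^\phi$.
\end{proposition}

\begin{proof}
The linearization of $\phi\mapsto H-v$ at $\phi=0$ is an operator $J=-\partial_t+\Delta+\cdots$ on sections of $\nu$, where the omitted terms are spatial and of lower order. For $\phi=O(\eps^{1/2})$ we have $H-v=J\phi+O(\eps)$. So Proposition \ref{prop:projected} gives
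\[
\eta(\phi)=J\phi+\mathcal R(\phi),\qquad\mathcal R(\phi)=O(\eps^{3/4}).
\]
The parameter $s$ turns this into a Lipschitz estimate. Suppose that $\phi=O(\eps^{1/2})$ and $\phi'-\phi=O(\eps^c)$, with $c\ge1/2$. The family $\phi+s\eps^{1/2-c}(\phi'-\phi)$ is $O(\eps^{1/2})$, and it equals $\phi'$ at $s=\eps^{c-1/2}$. Along this family $\partial_s\mathcal R=O(\eps^{3/4})$. Hence
\[
\mathcal R(\phi')-\mathcal R(\phi)=O(\eps^{c+1/4}).
\]
Put $\phi_0=0$, and solve the linear parabolic equations $J\phi_{i+1}=-\mathcal R(\phi_i)$ on the closed manifold $N$, with zero initial data. By induction $\phi_{i+1}-\phi_i=O(\eps^{(3+i)/4})$. Therefore
\[
\eta(\phi_{i+1})=\mathcal R(\phi_{i+1})-\mathcal R(\phi_i)=O(\eps^{1+i/4}).
\]
For $i=4K$ this gives $\chi\zeta_\eta=O(\eps^K)$.
\end{proof}

From now on we fix $K=n+4$, together with the chart and the tensor $h$ of Proposition \ref{prop:approx}. We put
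\[
g=\hat g+h,\qquad W=W(h),\qquad\bS=\bT-W,\qquad e=\Lie_\bS g+2\Rc_g=O(\eps^K).
\]
Since $h=O(\eps)$, we still have $g-\bar g=O(\rho)$. The connections of $g$ and $\hat g$ differ by $O(\eps/\rho)$. So \eqref{eq:hess} also holds for $g$ and $\bS$, and
\begin{equation}\label{eq:rough}
W=O(\eps/\rho),\qquad\Rc_g=\Rc_b+O(\eps\rho^{-2}),\qquad\Rm_g=O(1+\eps\rho^{-3}).
\end{equation}
By \eqref{eq:o} we have $\tr_go_\xi=O(\eps/\rho)$. Taking the trace in \eqref{eq:hess}, we obtain for bounded $u$
\begin{equation}\label{eq:box}
(\bS-\Delta_g)u=(\bT_B-\Delta_b)u+O(\eps/\rho).
\end{equation}

\section{Estimating the geometric quantities}
So far we only know $|R_g|\le C/\eps$. The evolution equation gives much more. In the next statement, $H$ is extended to be constant on the fibers near $N$.

\begin{proposition}\label{prop:scalar}
We have $|R_g-R_b|\le C(\eps/\rho)^{1/2}$. Moreover, as $\eps\to0$, uniformly in $t$,
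\[
\sup_M|W|\to0,\qquad\sup_N\bigl|\eps|\Rc_g|-2|H|\bigr|\to0,\qquad\sup_M\bigl|R_g-R_b-(1-V^{-1})|H|^2\bigr|\to0 .
\]
\end{proposition}

\begin{proof}
Let $f=R_g-R_b$, which is $O(\eps\rho^{-2})$ by \eqref{eq:rough}. From \eqref{eq:evolR} and \eqref{eq:box},
\begin{equation}\label{eq:lapf}
\Delta f=\bS f-2|\Rc_g|^2+O(1)=O(1+\eps\rho^{-3}).
\end{equation}
Put $w=(\eps/\rho)^{1/2}$. On $\{r\ge\eps^{1/3}\}$ we have $|f|\le C\eps\rho^{-2}\le Cw$. On $\{r\le\eps^{1/3}\}$, \eqref{eq:lapf} gives $|\Delta f|\le Cw\rho^{-2}$. There, \eqref{eq:barrier} and $g-\bar g=O(\rho)$ give $-\Delta w\ge w\rho^{-2}/8$ for small $\eps$. The maximum principle yields $|f|\le Cw$.

The quantities $|W|$, $|f|$ and $1-V^{-1}$ are small wherever $r/\eps$ is large. So it suffices to prove the three limits on $\{r\le A\eps\}$, for each fixed $A$. Take any sequence $\eps\to0$ and any convergent sequence of points of $N\times[0,T]$. Around these points, the metrics $\eps^{-2}g$ converge smoothly to $\RR^m\times(X,\tau_1)$. Below we identify tensors with their components in orthonormal frames.

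Along a subsequence, $h/\eps$ converges smoothly to a bounded tensor $h_\infty$ which is constant along $\RR^m$. Multiply \eqref{eq:leading} by $\eps$. Since $H-v\to0$, we get $L_0h_\infty=0$. The field $W$ converges to $W_\infty=\dv h_\infty-\frac12\nabla\tr h_\infty$. On a Ricci-flat manifold, $\dv-\frac12\nabla\tr$ intertwines $\Delta_L$ with the rough Laplacian, so $\Delta W_\infty=0$. By \eqref{eq:rough}, $W_\infty$ tends to zero at infinity in $X$. Hence $W_\infty=0$. By \eqref{eq:first},
\[
\Rc_g=\tfrac12(e-\Lie_\bS g)=o_v+\tfrac12\Lie_Wg+O(1)\qquad\text{near }N .
\]
So $\eps\Rc_g$ converges to the tensor $o_H$ of $\tau_1$. This proves the first two limits.

In the rescaled metric, $f$ and its Laplacian are locally uniformly bounded. Hence $|\nabla f|_g\le C/\eps$ on these regions, and $f$ subconverges in $C^1_{\rm loc}$ to a function $f_\infty$. As $|\partial_tf|\le C/\eps$, we have $\eps^2\bS f\to0$. By \eqref{eq:lapf} and \eqref{eq:o},
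\[
\Delta f_\infty=-2|o_H|^2=|H|^2\Delta(1-V^{-1}).
\]
Thus $f_\infty-|H|^2(1-V^{-1})$ is a bounded harmonic function on a complete Ricci-flat manifold. It is constant by Yau's Liouville theorem. The constant is zero, because $|f|\le Cw$. This proves the third limit.
\end{proof}

\section{Estimating the spectrum}
\begin{proposition}\label{prop:spectrum}
There is a constant $C$, independent of $\eps$ and $t$, such that every symmetric two-tensor $k$ on $M$, invariant or not, satisfies
\[
q(k):=\int_M\bigl(|\nabla k|^2-2\langle\Rm(k),k\rangle\bigr)dV_g\ \ge\ -C\int_M|k|^2dV_g .
\]
\end{proposition}

We first reduce the estimate to the zero modes on a single fiber, and then use the flow equation to treat these.

\subsection{Reduction to the zero modes}
Let $r_1<r_0/2$ be a small constant, to be fixed independently of $\eps$. The curvature is uniformly bounded on $\{r>r_1/2\}$. If $\varphi_1^2+\varphi_2^2=1$, then
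\[
q(k)=q(\varphi_1k)+q(\varphi_2k)-\int(|\nabla\varphi_1|^2+|\nabla\varphi_2|^2)|k|^2dV_g .
\]
So we may assume that $k$ is supported in $\{r<r_1\}$.

Write $dV_g=2\pi\eps\,d\mu_y\,dV_\gamma(y)$, where $d\mu_y=(1+O(\rho))d\mu$ is a measure on the fiber of $E$ over $y$. Let $\nabla'$ and $\nabla''$ be the restrictions of the connection of $g$ to vectors tangent and $g$-orthogonal to the fibers. We discard $|\nabla''k|^2$. It then suffices to prove, on each fiber,
\begin{equation}\label{eq:fiber}
q_y(k):=\int\bigl(|\nabla'k|^2-2\langle\Rm(k),k\rangle\bigr)d\mu_y\ \ge\ -C\|k\|^2,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(d\mu_y)$.

The operator of $q_y$ is $L=(\nabla')^*\nabla'-2\Rm$. The adjoint is the same for $d\mu_y$ and for $dV_g$. Since $g-\bar g=O(\rho)$, the operator $L-L_0$ takes $O(w)$ to $O(w/\rho)$, and
\[
|q_y(k)-q_0(k)|\le C\int\rho\,\bigl(|\nabla k|^2+\rho^{-2}|k|^2\bigr)d\mu,
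\]
with the connection of the model on the right. By Lemma \ref{lem:inner}(a) we can now fix $r_1$ so that $q_y(k')\ge c\|k'/\rho\|^2$ whenever $k'$ is supported in $\{r<2r_1\}$ and is orthogonal, in the model, to all $\zeta_\xi$.

Let $\chi_1(r)$ be equal to $1$ for $r\le r_1$ and supported in $\{r<2r_1\}$. Decompose $k=z+k'$, with $z=\chi_1o_\xi$ and with $k'$ as above. Pairing with $\zeta_\xi$ gives $\eps|\xi|^2\le C\|k\|^2$. Since $L_0o_\xi=0$, we have
\begin{equation}\label{eq:Lz}
|Lz|\le C|\xi|\eps\rho^{-3}.
\end{equation}
By \eqref{eq:integrals} this gives $\|\rho Lz\|^2\le C\eps|\xi|^2$. Therefore
\[
q_y(k)\ge q_y(z)-2\|\rho Lz\|\,\|k'/\rho\|+c\|k'/\rho\|^2\ge q_y(z)-C\eps|\xi|^2 .
\]
Hence \eqref{eq:fiber}, and with it Proposition \ref{prop:spectrum}, follows from the next lemma.

\subsection{The zero modes}
The bound \eqref{eq:Lz} by itself gives only $|q_y(z)|\le C|\xi|^2$. We need to gain a factor of $\eps$.

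\begin{lemma}
We have $|q_y(\chi_1o_\xi)|\le C\eps|\xi|^2$.
\end{lemma}

\begin{proof}
Fix a point $y_0$, a time $t_0$ and a unit vector $\xi\in\nu_{y_0}$. Choose a time-independent function $u$ on $B$ which has gradient $\xi$ and vanishing Hessian at $y_0$, with respect to $b(t_0)$. These functions can be taken from a bounded family. Extend $\xi$ to a section of $\nu$ as the normal gradient of $u$. Then $z=\chi_1o_\xi=O(\eps\rho^{-2})$ is defined on $M\times[0,T]$.

All integrals below are taken over the fiber at $(y_0,t_0)$. Put $\varpi=1+\eps\rho^{-2}$. By \eqref{eq:integrals},
\begin{equation}\label{eq:negligible}
\int\varpi\cdot\eps\rho^{-2}\,d\mu\le C\eps .
\end{equation}
So tensors that are $O(\varpi)$ may be neglected when paired with $z$.

Let $Z=\nabla_g^2u$ and $\psi=(\bS-\Delta_g)u$. By \eqref{eq:hess},
\[
Z=z+S,\qquad S=\nabla_b^2u+O(\eps/\rho).
\]
On our fiber $|S|\le C(\rho+\eps/\rho)=C\rho\varpi$, by the choice of $u$. So \eqref{eq:Lz} and \eqref{eq:negligible} give $|\int\langle S,Lz\rangle d\mu_y|\le C\eps$. Since $L$ is symmetric, it remains to show that
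\begin{equation}\label{eq:goal}
\Bigl|\int\langle LZ,z\rangle\,d\mu_y\Bigr|\le C\eps .
\end{equation}

Define $\mathcal DA=\Lie_\bS A+\Rc_g\circ A+A\circ\Rc_g$. The commutation formula \eqref{eq:commute} reads
\[
\mathcal DZ+LZ+(\nabla'')^*\nabla''Z=\nabla^2\psi+O(1).
\]
The orthogonal complement of the fibers has an orthonormal frame $e_a=c_a^b(y,t)\partial_{y^b}+O(\rho)$. Thus $\dv e_a=O(1)$, and $\nabla_{e_a}$ preserves each class $O(w)$. As $Z=O(\varpi)$, we get $(\nabla'')^*\nabla''Z=O(\varpi)$.

Next, $\mathcal DS=O(\varpi)$. Indeed, $S=O(1)$ and $\Rc_g=O(\varpi)$, while $\Lie_\bS$ takes $O(\eps/\rho)$ to $O(\varpi)$. The tensor $\nabla_b^2u$ is a sum of terms $u_0\,du_1du_2$ with bounded functions $u_i$, and $\Lie_\bS du_i=d(\bS u_i)=O(\varpi)$ by \eqref{eq:hess}. We conclude that
\[
LZ=\nabla^2\psi-\mathcal Dz+O(\varpi).
\]
Each of the first two terms may be as large as $\eps\rho^{-3}$. We show that, to leading order, each becomes a divergence when paired with $z$.

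By \eqref{eq:box}, $\psi$ is a bounded function on $B$ plus $O(\eps/\rho)$. So $d\psi=O(\varpi)$ and $\rho\nabla^2\psi=O(\varpi)$. In $\int\langle\nabla^2\psi,z\rangle d\mu_y$ we may therefore replace the metric, connection and measure by those of the model, at a cost of $C\eps$ by \eqref{eq:negligible}. In the model $\dv o_\xi=0$, so the integral becomes $-\int o_\xi(\nabla\chi_1,\nabla\psi)\,d\mu$. This is at most $C\eps$ in absolute value, because $\nabla\chi_1$ is supported in $\{r\ge r_1\}$.

Finally, $2\langle\mathcal Dz,z\rangle=\bS|z|^2+e*z*z$. In a trivialization write $\bS=\partial_t+S^a\partial_{y^a}+U$, where $S^a=O(1)$ and $U$ is tangent to the fibers. Derivatives of $|z|^2$ in $t$ and $y$ are $O(\eps^2\rho^{-4})$, and so contribute at most $C\eps$. The trace of the equation $\Lie_\bS g=e-2\Rc_g$ gives
\[
\dv U=\tfrac12\tr e-R_g-\tfrac12\tr\partial_tg-\dv(S^a\partial_{y^a}).
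\]
The last two terms involve only derivatives in $t$ and $y$, so they are $O(1)$. By Proposition \ref{prop:scalar}, $|R_g|\le C$. Hence $|\dv U|\le C$. Since $U$ is tangent to the fibers, $\dv U$ is also its divergence with respect to $d\mu_y$. Therefore
\[
\Bigl|\int U|z|^2\,d\mu_y\Bigr|=\Bigl|\int|z|^2\dv U\,d\mu_y\Bigr|\le C\eps .
\]
This proves \eqref{eq:goal}.
\end{proof}

\section{Constructing the flows and estimating their distances}
Let $\tilde g$ and $\tilde e$ be the pull-backs of $g$ and $e$ by the flow of $\bS$, so that $\partial_t\tilde g=-2\Rc_{\tilde g}+\tilde e$. After parabolic rescaling by $\eps^{-2}$, these metrics have uniform bounds on the curvature and all its derivatives, and a uniform lower bound on the injectivity radius. By \eqref{eq:deturck}, the metric $\tilde g+k$ is a Ricci flow up to the diffeomorphisms generated by $-W(k)$, provided that
\begin{equation}\label{eq:k}
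\partial_tk=\Delta_Lk-\tilde e-Q(k).
\end{equation}
Here $\Delta_L$, $Q$ and $W(k)$ refer to the background $\tilde g$.

\begin{proposition}\label{prop:exact}
Let $\eps$ be small, and let $k_0$ be a smooth symmetric two-tensor with $\eps^j|\nabla^jk_0|\le\eps^{n+4}$ for $0\le j\le3$. Then the solution of \eqref{eq:k} with initial value $k_0$ exists on $[0,T]$, and $\eps^j|\nabla^jk|\le C\eps^3$ for $0\le j\le2$.
\end{proposition}

\begin{proof}
Let $\mathcal N(t)$ be the supremum of the parabolic $C^{2,1/2}$ norms of $k$ on cylinders of radius $\eps$ in $M\times[0,t]$, each rescaled to unit size. This function is continuous, and $\mathcal N(0)\le C\eps^K$. The solution can be continued as long as $\mathcal N\le\eps^3$.

Suppose that $\mathcal N(t_1)\le\eps^3$. On $[0,t_1]$ we then have $|\langle Q(k),k\rangle|\le C\eps|k|^2+C\eps^3|\nabla k|^2$. Also $\int|\nabla k|^2\le q(k)+C\eps^{-2}\int|k|^2$. When we differentiate $|k|^2$, the Ricci terms in $\Delta_L$ cancel those coming from $\partial_t\tilde g$. The volume form contributes the scalar curvature, which is uniformly bounded. Hence
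\[
\frac{d}{dt}\int|k|^2\le-(2-C\eps^3)\,q(k)+C\int|k|^2+\int|\tilde e|^2\le C\int|k|^2+C\eps^{2K},
\]
by Proposition \ref{prop:spectrum}. Gronwall's inequality gives $\|k\|_{L^2}\le C\eps^K$ on $[0,t_1]$. The local $L^2$-to-$L^\infty$ and Schauder estimates at scale $\eps$ now give
\[
\mathcal N(t_1)\le C\Bigl(\eps^{-n/2}\sup_{[0,t_1]}\|k\|_{L^2}+\mathcal N(t_1)^2+\eps^K\Bigr)\le C\eps^6 .
\]
For small $\eps$ this is less than $\eps^3/2$. So the bound $\mathcal N\le\eps^3$ persists up to time $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $k_0=0$. By uniqueness $k$ is invariant. Push it forward by the flow of $\bS$, keeping the same name. Let $\Phi_t$ be the flow of the spatial part of $\bS-W(k)$. It commutes with the circle action, and so it preserves $N$. Define
\[
g_\eps(t)=\Phi_t^*(g+k),\qquad\Pi_{\eps,t}=\Psi_t^\phi\circ\pi\circ\Phi_t .
\]
Then $g_\eps$ is a Ricci flow. The curvatures of $g+k$ and $g$ differ by at most $C\eps$, and $|W(k)|\le C\eps^2$. Near $N$, the function $r$ of the theorem is $r\circ\Phi_t$ in our notation. Elsewhere the two are comparable.

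(1) We have $|g+k-\hat g|\le C\eps$ and $\hat g\ge\pi^*b$. Away from $N$ the quotient metric of $\hat g$ converges to $b$, and all orbits have length at most $2\pi\eps$. Every point of $M$ lies within distance $C\delta$ of $\{r\ge\delta\}$ when $\delta\ge\eps$ is small. Curves in $B$ can be pushed off $N$ with an arbitrarily small change of length. These facts give the convergence of distances. The convergence of measures follows from the formula for $\hat g$.

Balls of a fixed small radius are uniformly bi-Lipschitz to domains in $\RR^m\times(X,\tau_\eps)$, or in the product of $\RR^{n-1}$ with a circle. These models are Ricci-flat, so the Bishop--Gromov and Buser inequalities hold on them. As the diameter is uniformly bounded, so are the doubling and Poincar\'e constants.

(2) The submanifold $\Pi_{\eps,t}(N)=F_t^\phi(N)$ converges smoothly to $F_t(N)$, since $\phi=O(\eps^{3/4})$. In the chart, the velocity of $\Pi_{\eps,t}(p)$ is
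\[
\pi_*(\bS-W(k))-\bT_B=-(1-V^{-1})Y^{\rm ver}-\pi_*(W+W(k)).
\]
Its norm is at most $C\eps/\rho$. On $N$, the flow $\Phi_t$ is generated by $Y^{\rm hor}-W-W(k)$. Here $-Y^{\rm hor}$ is the tangential velocity of $F^\phi$, which tends to zero because $\partial_tF$ is normal. Also $W\to0$ by Proposition \ref{prop:scalar}. So $\Phi_t|_N\to\mathrm{id}$, and $\Pi_{\eps,t}|_N\to F_t$.

(3) The curvature bound follows from \eqref{eq:rough}. It gives
\[
\int_{\{r\ge A\eps\}}|\Rm|^2dV\le C(\eps+A^{-3}).
\]
On $\{r\le A\eps\}$, the rescaled metrics converge in $C^2$ to $\RR^m\times(X,\tau_1)$, uniformly along $N$. The integral of $|\Rm|^2$ is scale invariant in dimension four. Letting $\eps\to0$ and then $A\to\infty$, we obtain the limit measure, with the multiple $\int_X|\Rm|^2dV_{\tau_1}$. The limit of $\eps|\Rc|$ is given by Proposition \ref{prop:scalar}.

(4) This also follows from Proposition \ref{prop:scalar}. Indeed $1-V^{-1}=\eps/(2r+\eps)$ near $N$, and the mean curvature of $F^\phi$ converges to that of $F$.
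\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:euclid}]
Regard $F_t$ as a mean curvature flow in $\RR^{m+3}$. It stays in a ball, which we place in a flat torus so large that distances in the ball are unchanged. There $F_0(N)$ is null-homologous, so Theorem \ref{thm:main} applies. The fixed set of an isometric action is totally geodesic. The two limits follow from (1), (2) and (4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:worldlines}]
The set $\bigcup_tF_t(N)$ is compact and has dimension at most $n-3$. So its complement in $B$ is dense. Fix a point $a$ in the complement, and choose $q\in\Pi_{\eps,0}^{-1}(a)$. By the velocity bound in (2), $\Pi_{\eps,t}(q)$ stays within distance $C(a)\eps$ of $a$ for all $t$, once $\eps$ is small. By (1) and (2), $d_{g_\eps(t)}(p,q)\to d_{b(t)}(F_t(p),a)$ uniformly in $t$. Now let $a$ tend to $F_0(p)$ sufficiently slowly as $\eps\to0$.
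\end{proof}

\section{Discussion}
We close with two questions that our argument does not answer.

\subsection{Singularities and weak flows}
Theorem \ref{thm:main} holds on any closed interval on which the mean curvature flow is smooth and embedded. For the equations in \cite{Ilm,BOS,PPS}, convergence continues past singularities in the sense of Brakke. It is natural to ask for an analogue here. Suppose that Ricci flows with bounded scalar curvature and bounded $\int|\Rm|^2$ collapse by one dimension to a smooth limit. Does the concentration set, with a suitable multiplicity, always move as a Brakke flow? One would also like to know what the flows $g_\eps$ do near the first singular time of $F_t$.

\subsection{Higher codimension}
Codimension three comes from the Taub--NUT space, whose stability was used in Lemma \ref{lem:inner}. In codimension $k\ge4$, the natural models are the Riemannian Schwarzschild metrics asymptotic to $\RR^k\times S^1$. These are linearly unstable, so our proof does not extend to them. We do not know whether mean curvature flows of every codimension are limits of Ricci flows.

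\end{document}
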